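\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\me}{\mathrm e}
\newcommand{\mi}{\mathrm i}
\newcommand{\dif}{\mathrm d}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Uniform $L^4$ estimate for eigenfunctions]{On the uniform $L^4$ estimate for Laplace eigenfunctions on $\mathbb T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zygmund's inequality $\|\phi\|_{L^4}\leq C\|\phi\|_{L^2}$ for all Laplace eigenfunctions on $\T^3$, apart from $O(T^{1-\delta})$ of the eigenvalues up to $T$, by counting parallelograms. From Vojta's height inequality, whose proof was recently announced, we deduce it for every eigenvalue of every flat three-dimensional torus.
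\end{abstract}
\maketitle

\section{Introduction}
Uniform bounds for toral eigenfunctions go back to Cooke~\cite{Cooke} and Zygmund~\cite{Zygmund}. Every Laplace eigenfunction on $\T^2$ satisfies
\begin{equation}\label{zygmund}
 \|\phi\|_{L^4}\leq C\|\phi\|_{L^2}
\end{equation}
with $C$ independent of the eigenvalue. Bourgain~\cite{Bourgain} conjectured a uniform $L^p$ bound on $\T^d$ for all $p<2d/(d-2)$, see also \cite[Section 1.3]{BZ}. The inequality \eqref{zygmund} itself is false for $d\geq4$, so it is undecided only for $d=3$. In that dimension the divisor bound gives
\begin{equation}\label{loss}
 \|\phi\|_{L^4(\T^3)}\lesssim_\varepsilon N^\varepsilon\|\phi\|_{L^2(\T^3)},\qquad -\Delta\phi=4\pi^2N\phi,
\end{equation}
and so does the decoupling theorem of Bourgain-Demeter~\cite{BD}.

Several losses of this kind have lately been removed. Pezzi~\cite{Pezzi} obtained sharp bounds for $d\geq5$ and $p>2d/(d-4)$. On $\T^2$, Xie-Zhang~\cite{XZ} proved the conjecture for $p<6$, and Zhang-Zhang~\cite{ZZ} derived it for all finite $p$ from Vojta's height inequality. On $\T^3$, lossless subcritical decoupling~\cite{Dec} concerns the range $p<4$. At $p=4$, Benatar-Maffucci~\cite{BM} treated the eigenfunction whose Fourier coefficients are all equal, and Jing-Wu~\cite{JW} bounded the additive energy of any $n$ points on a sphere by $O_\varepsilon(n^{2+\varepsilon})$. The exponent $4$ is critical for surfaces in $\R^3$. For the integer paraboloid the optimal constant is $(\log N)^{1/4}$, by Herr-Kwak~\cite{HK}, so curvature alone cannot give \eqref{zygmund}.

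Our first result removes the loss in \eqref{loss} for almost all eigenvalues and arbitrary Fourier coefficients.
\begin{thm}\label{thm:almost}
There are absolute constants $C,\delta>0$ and a set $\mathcal B\subset\mathbb N$ with
\[
 \#(\mathcal B\cap[1,T])\leq CT^{1-\delta},\quad\forall T\geq1,
\]
such that for $N\notin\mathcal B$, every solution of $-\Delta\phi=4\pi^2N\phi$ on $\T^3=\R^3/\Z^3$ satisfies
\[
 \|\phi\|_{L^4(\T^3)}\leq C\|\phi\|_{L^2(\T^3)}.
\]
\end{thm}
\begin{remark}
The set $\mathcal B$ which we construct contains only $O(T^{19/20})$ squarefree integers up to $T$. The exponents have not been optimized.
\end{remark}

To reach the remaining eigenvalues we use Vojta's height inequality \cite[Conjecture 3.4.3]{Vojta}, in the case of rational points and empty boundary.

\medskip
\noindent\textbf{(V)} \emph{Let $W$ be a smooth projective variety over $\Q$ with canonical divisor $K_W$, let $B$ be an ample divisor, and let $\gamma>0$. Then there is a proper Zariski closed set $Z\subset W$ such that}
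\[
 h_{K_W}(P)\leq\gamma h_B(P)+O(1),\quad\forall P\in(W\setminus Z)(\Q).
\]

A proof of Vojta's inequality was announced by OpenAI in 2026, as reported in \cite{ZZ}, where the empty-boundary case is also the input. We have not checked that proof, and so we keep (V) in the statement.
\begin{thm}\label{thm:all}
Assume \textup{(V)}. There is an absolute constant $C$ such that \eqref{zygmund} holds for every Laplace eigenfunction on every flat three-dimensional torus, with the volume normalized to be $1$.
\end{thm}
\begin{remark}
Theorem~\ref{thm:almost} does not depend on \textup{(V)}. Without \textup{(V)} we do not obtain \eqref{zygmund} for $N\in\mathcal B$, and neither theorem covers $4<p<6$.
\end{remark}

We count parallelograms, as in the work of Liu-Zheng~\cite{LZ} on the hyperbolic Schr\"odinger equation on $\T^3$. They remove the $N^\varepsilon$ loss from an $L^4$ estimate by writing it as a sum over parallelograms and sorting these according to whether a side lies on the null cone. A definite form has no real null vectors, but it has many modulo a prime. We sort parallelograms by the size of the modulus to which their sides are null. Divisibility takes the place of the Szemer\'edi-Trotter theorem used in \cite{LZ}, and this is what separates the sphere from the paraboloid.

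Three other known devices enter. We symmetrize over the three pairings of four points on a sphere, as Foschi~\cite{Foschi} did for the continuous extension inequality. We average valuations over pairs of points on a circle, following Cilleruelo-C\'ordoba~\cite{CC}. Finally, the use of Vojta's inequality on a blow-up to control common divisors is due to Silverman~\cite{Silverman}, and we learned of its relevance to eigenfunctions from \cite{ZZ}.

Section~\ref{sec:almost} sets up the counting problem and proves Theorem~\ref{thm:almost}. Section~\ref{sec:all} derives a bound for certain fractions from (V) and then proves Theorem~\ref{thm:all}.

\section{Estimate for Almost All Eigenvalues}\label{sec:almost}
\subsection{Notations}
The constants implied by $\lesssim$ and $O(\cdot)$ are absolute unless stated otherwise. From now on $p$ is a prime and $\nu_p$ is the $p$-adic valuation. A definition given for the index $1$ extends to the indices $2,3$ by permutation.

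We call a finite set $S\subset\R^3$ \emph{admissible} if $S=-S$, all inner products of its elements are integers, and $|\xi|^2$ has the same value $N\geq1$ on $S$. The main example is
\[
 S_N=\{\xi\in\Z^3\mid|\xi|^2=N\}.
\]

\subsection{A fact from graph theory}
We use the weighted form of Tur\'an's theorem.
\begin{thm}[Motzkin-Straus~\cite{MS}]\label{thm:MS}
Suppose a finite simple graph has no clique with $k+1$ vertices. Then for every function $F\geq0$ on its vertices,
\[
 \sum_{v\sim w}F(v)F(w)\leq\Big(1-\frac1k\Big)\Big(\sum_vF(v)\Big)^2,
\]
where the left side runs over ordered pairs of adjacent vertices.
\end{thm}

\subsection{Preparation}\label{subsec:prep}
Let $S$ be admissible and let $f\colon S\to[0,\infty)$ be even with $\|f\|_{\ell^2}=1$. Put
\[
 \cQ=\Big\{(\xi_0,\xi_1,\xi_2,\xi_3)\in S^4\Bigm|\sum_{i=0}^3\xi_i=0,\quad \xi_0+\xi_i\neq0\text{ for }i=1,2,3\Big\}.
\]
For $Q\in\cQ$ and $\cQ'\subset\cQ$ we write
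\[
 f(Q)=\prod_{i=0}^3f(\xi_i),\qquad\Omega(\cQ')=\sum_{Q\in\cQ'}f(Q),\qquad\Omega=\Omega(\cQ).
\]
If $\hat\phi$ is supported in $S$ and $\|\phi\|_{L^2}=1$, take $f(\xi)^2=\frac12(|\hat\phi(\xi)|^2+|\hat\phi(-\xi)|^2)$. Then $|\hat\phi|\leq\sqrt2f$. For each $i$, the zero-sum quadruples with $\xi_0+\xi_i=0$ have total weight $1$. Expanding the fourth power, we get
\begin{equation}\label{reduction}
 \|\phi\|_{L^4}^4\leq4(3+\Omega).
\end{equation}
Our task is thus to show $\Omega\lesssim1$.

For $Q\in\cQ$ set $m_i=\xi_0+\xi_i$ and $X_i=|m_i|^2$, $i=1,2,3$. We have $m_1+m_2+m_3=2\xi_0$ and $m_1\cdot(m_2+m_3)=|\xi_0|^2-|\xi_1|^2=0$. Together with its permutations, this shows that the $m_i$ are pairwise orthogonal. Hence the $X_i$ are positive integers with
\begin{equation}\label{sum}
 X_1+X_2+X_3=4N.
\end{equation}
The points $\xi_0,-\xi_2,\xi_1,-\xi_3$ form a parallelogram with sides $m_2,m_3$ and center $m_1/2$. A permutation of $\xi_1,\xi_2,\xi_3$ permutes the $X_i$ and preserves $f(Q)$. This is what we mean by \emph{symmetry} below.

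Next we group the parallelograms by their centers. For $m\neq0$, let
\[
 V_m=\Big\{v\neq0\Bigm|\frac{m+v}2,\frac{m-v}2\in S\Big\},\qquad F_m(v)=f\Big(\frac{m+v}2\Big)f\Big(\frac{m-v}2\Big).
\]
The set $V_m$ lies on the circle $|v|^2=n$ in the plane $m^\perp$, where $n=4N-|m|^2$. The function $F_m$ is even and $\sum_m\sum_vF_m(v)^2\leq1$. Through $v=\xi_0-\xi_1$ and $w=\xi_2-\xi_3$, the quadruples $Q\in\cQ$ with $m_1=m$ correspond bijectively to the pairs $(v,w)\in V_m^2$ with $w\neq\pm v$. In these terms
\begin{equation}\label{vw}
 f(Q)=F_m(v)F_m(w),\qquad X_2=\tfrac14|v+w|^2,\qquad X_3=\tfrac14|v-w|^2.
\end{equation}
Any subset $\cQ'\subset\cQ$ defined by a condition on $(X_1,X_2,X_3)$ therefore determines a simple graph $\Gamma_m(\cQ')$ on $V_m$. Part (i) of the next lemma is the argument of \cite[Proposition 2.6]{LZ}.

\begin{lem}\label{lem:graph}
Let $\cQ'$ be such a subset.
\begin{enumerate}
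\item[(i)] If for each $m$ the ratio $X_2/X_3$ takes at most $L$ values on $\{Q\in\cQ'\mid m_1=m\}$, then $\Omega(\cQ')\leq2L$.
\item[(ii)] If no graph $\Gamma_m(\cQ')$ has a clique with $k+1$ vertices, then $\Omega(\cQ')\leq(1-1/k)(\Omega+2)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $X_2+X_3=n$, the ratio determines $v\cdot w=X_2-X_3$. For given $v$ this leaves at most two choices of $w$. So in (i) all degrees are at most $2L$, and we apply $2F_m(v)F_m(w)\leq F_m(v)^2+F_m(w)^2$. For (ii), we have
\begin{equation}\label{diagonal}
 \Big(\sum_vF_m(v)\Big)^2=\sum_{w\neq\pm v}F_m(v)F_m(w)+2\sum_vF_m(v)^2.
\end{equation}
The sum of \eqref{diagonal} over $m$ is at most $\Omega+2$, and Theorem~\ref{thm:MS} applies.
\end{proof}

We now attach some integers to $Q$. Write in lowest terms
\[
 \frac{X_i}{4N}=\frac{a_i}{c_i},\qquad 1-\frac{X_i}{4N}=\frac{b_i}{c_i},
\]
so that $a_1,b_1,c_1$ depend only on $m_1$. Also put
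\[
 G=\gcd(X_1,X_2,X_3),\quad M=\frac{4N}G,\quad\alpha_1=\frac{\gcd(X_2,X_3)}G,\quad e_1=\frac{\gcd(X_1,4N)}G.
\]
For $p\nmid2N$, the condition $p\mid b_1$ says that the diagonals $v,w$ of the parallelogram are null modulo $p$, and $p\mid\alpha_1$ says that both its sides are null modulo $p$.

By \eqref{sum}, no prime divides three of the four integers $X_1/G$, $X_2/G$, $X_3/G$, $M$. Their six pairwise greatest common divisors, which are the $\alpha_i$ and the $e_i$, are therefore pairwise coprime. From $X_1/G=a_1e_1$, $M=c_1e_1$ and $(X_2+X_3)/G=b_1e_1$ we obtain
\begin{equation}\label{divides}
 \alpha_2\alpha_3\mid a_1,\qquad e_2e_3\mid c_1,\qquad\alpha_1\mid b_1.
\end{equation}
Let $k_1$ be the integer $a_1/(\alpha_2\alpha_3)$, and write $X_2/X_3=y/z$ in lowest terms. Then
\begin{equation}\label{factor}
 X_1=G\alpha_2\alpha_3e_1k_1,\quad y=\alpha_3e_2k_2,\quad z=\alpha_2e_3k_3,\quad y+z=\frac{b_1e_1}{\alpha_1}.
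\end{equation}
The point of the following lemma is that $\nu_p(y+z)$ is essentially a distance on a line.

\begin{lem}\label{lem:position}
Fix $m\neq0$. All the ratios $X_2/X_3$ with $m_1=m$ lie in one class of $\Q^\times$ modulo squares. Moreover, there are even functions $t_p\colon V_m\to\Z$ such that for $w\neq\pm v$,
\begin{equation}\label{distance}
 y+z=\theta D(v,w),\qquad D(v,w):=\prod_pp^{|t_p(v)-t_p(w)|},
\end{equation}
with $\theta=\theta(v,w)\in\{1,2,4\}$. In particular $D(v,w)\mid n$, and the values of $t_p$ lie in an interval of length $\nu_p(n)$. If $S=S_N$ and $\nu_p(|m|^2)$ is odd, then $t_p$ is constant.
\end{lem}
\begin{proof}
We may assume that $V_m$ contains a pair with $w\neq\pm v$. Identify $m^\perp$ with $\mathbb C$, so that $w/v=(v\cdot w+\mi\,v\wedge w)/n$. Inner products in $V_m$ are integers, hence so is
\[
 (v\wedge w)(v'\wedge w')=(v\cdot v')(w\cdot w')-(v\cdot w')(w\cdot v').
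\]
The nonzero numbers $v\wedge w$ are thus rational multiples of each other. The first assertion follows, because $4X_2X_3=(v\wedge w)^2$. It also follows that all quotients $w/v$ lie in one imaginary quadratic field $\mathbb K$. If $S=S_N$, then $|m|\,v\wedge w=\pm\det(m,v,w)\in\Z$, so $\mathbb K=\Q(\sqrt{-|m|^2})$.

Extend $\nu_p$ to $\mathbb K$, fix $v_0\in V_m$, and put $t_p(v)=\nu_p(v/v_0)$. If $p$ splits in $\mathbb K$, the extension is integer valued. Otherwise it is invariant under conjugation, and $|v/v_0|=1$ forces $t_p=0$. This gives the last assertion, since $p$ ramifies in that case.

With $\zeta=w/v$, formula \eqref{vw} reads
\[
 4X_2/n=2+\zeta+\zeta^{-1},\qquad4X_3/n=2-\zeta-\zeta^{-1}.
\]
Let $\mu$ be the smaller valuation of these two numbers. Since $y+z=n/\gcd(X_2,X_3)$, we have $\nu_p(y+z)=\nu_p(4)-\mu$. If $\nu_p(\zeta)\neq0$, then $\mu=-|\nu_p(\zeta)|$. If $\nu_p(\zeta)=0$, then $0\leq\mu\leq\nu_p(4)$, as the two numbers add up to $4$. This proves \eqref{distance}.
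\end{proof}

For the rest of this section $S=S_N$, and $q$ is the largest integer with $q^2\mid N$. We define the \emph{defect} of $Q$ by
\[
 \Lambda(Q)=\frac{b_1b_2b_3}{(\alpha_1\alpha_2\alpha_3)^2}=k_1k_2k_3\prod_{i=1}^3\frac{4N-X_i}{X_i}.
\]
By \eqref{sum}, the last product equals $4N\sum_iX_i^{-1}-1$. Hence
\begin{equation}\label{defect}
 \Lambda(Q)\geq k_1k_2k_3\,\frac{4N}{X_1}\geq1.
\end{equation}
Fix $\eta=1/600$ and $\delta=\eta/60$. We say that $Q$ is \emph{tight} if $\Lambda(Q)\leq N^\eta$ and \emph{loose} otherwise, and we split $\cQ=\cQ_{\rm tight}\cup\cQ_{\rm loose}$ accordingly.

\subsection{The contributions of loose parallelograms}
\begin{prop}\label{prop:loose}
For every $N$ we have
\begin{equation}\label{average}
 \sum_{Q\in\cQ}f(Q)\log\Lambda(Q)\leq6\,\Omega\log(8q)+12\log(16N).
\end{equation}
Consequently, if $8q\leq N^\delta$, then $\Omega(\cQ_{\rm loose})\leq\frac1{10}\Omega+O(1)$.
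\end{prop}
\begin{proof}
Fix $m_1=m$, write $F=F_m$, and let $p\mid b_1$. Then $p\nmid a_1c_1$, so $\nu_p(|m|^2)=\nu_p(4N)$ and $\nu_p(n)=\nu_p(4Nb_1)$. If $\nu_p(N)$ is odd, $t_p$ is constant. If it is even, $\nu_p(N)=\nu_p(q^2)$. In either case the values of $t_p$ lie in an interval of length $\nu_p(4q^2b_1)$. Therefore
\begin{align*}
 \sum_{v,w}F(v)F(w)|t_p(v)-t_p(w)|&=2\int_\R\Big(\sum_{t_p(v)\leq t}F(v)\Big)\Big(\sum_{t_p(w)>t}F(w)\Big)\dif t\\
 &\leq\frac12\nu_p(4q^2b_1)\Big(\sum_vF(v)\Big)^2.
\end{align*}
The integer $b_1/\alpha_1$ divides both $b_1$ and $y+z$. So \eqref{distance} gives
\[
 \log\frac{b_1}{\alpha_1}\leq\log4+\sum_{p\mid b_1}|t_p(v)-t_p(w)|\log p.
\]
Combining the two estimates,
\[
 \sum_{w\neq\pm v}F(v)F(w)\log\frac{b_1}{\alpha_1}\leq\log\big(8q\sqrt{b_1}\big)\Big(\sum_vF(v)\Big)^2.
\]
We insert \eqref{diagonal} and use $8q\sqrt{b_1}\leq16N$ to get
\[
 \sum_{w\neq\pm v}F(v)F(w)\log\frac{\sqrt{b_1}}{8q\,\alpha_1}\leq2\log(16N)\sum_vF(v)^2.
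\]
After summation over $m$ this becomes
\[
 \sum_{Q\in\cQ}f(Q)\log\frac{\sqrt{b_1}}{\alpha_1}\leq\Omega\log(8q)+2\log(16N).
\]
By symmetry the same holds for the indices $2$ and $3$. Since $\log\Lambda=2\sum_i\log(\sqrt{b_i}/\alpha_i)$, we obtain \eqref{average}. Finally, $\log\Lambda\geq0$ on $\cQ$ by \eqref{defect}, so the left side of \eqref{average} is at least $\eta\,\Omega(\cQ_{\rm loose})\log N$.
\end{proof}

\subsection{The contributions of tight parallelograms}
Proposition~\ref{prop:loose} shows that a large value of $\Omega$ must come mostly from tight parallelograms. These are very rigid.

\begin{lem}\label{lem:tight}
Suppose $8q\leq N^\delta$, and let $(v,w)\in V_m^2$ correspond to a tight $Q$. Then
\begin{equation}\label{sine}
 \frac{v\wedge w}n=\frac{\tau|m|}{D(v,w)},
\end{equation}
where $\tau$ is a nonzero rational number whose numerator and denominator are at most $N^{2\eta}$ in absolute value. Furthermore, $D(v,w)\geq N^{1/2-3\eta}$.
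\end{lem}
\begin{proof}
Put $k=k_1k_2k_3$. From \eqref{defect} we have $k\leq N^\eta$ and $|m|^2=X_1\geq N^{1-\eta}$. The integer $E=Ge_1e_2e_3$ divides $4N$ by \eqref{divides}, and \eqref{factor} gives
\[
 \det(m_1,m_2,m_3)^2=X_1X_2X_3=(G\alpha_1\alpha_2\alpha_3)^2Ek.
\]
So $Ek$ is a square. Write $E=E_0E_1^2$ with $E_0$ squarefree. Then $E_0\mid k$ and $E_1\mid2q$, whence $Ek\leq(2qk)^2$. Now
\[
 \frac{yz}{X_1}=\frac{e_2e_3k_2k_3}{Ge_1k_1},
\]
and on the right the numerator times the denominator equals $Ek$. Thus $\sqrt{yz/X_1}$ is rational, with numerator and denominator at most $2qk$. By \eqref{distance},
\[
 \frac{|v\wedge w|}n=\frac{2\sqrt{yz}}{y+z}=\frac2\theta\sqrt{\frac{yz}{X_1}}\cdot\frac{|m|}{D(v,w)}.
\]
This proves \eqref{sine}, as $4qk\leq N^{2\eta}$. The lower bound for $D(v,w)$ follows from $|v\wedge w|\leq n$.
\end{proof}

\begin{prop}\label{prop:tight}
The number of $N\in(T/2,T]$ such that $8q\leq N^\delta$ and some graph $\Gamma_m(\cQ_{\rm tight})$ has a clique with five vertices is $O(T^{19/20})$.
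\end{prop}
\begin{proof}
Let $v_1,\dots,v_5\in V_m$ be a clique. Write $s_{ij}=v_i\wedge v_j/n$ and $D_{ij}=D(v_i,v_j)$, and let $\tau_{ij}$ be the corresponding numbers in \eqref{sine}. Since $4N=n+|m|^2$, it is enough to count the possible pairs $(n,|m|^2)$.

\textbf{Step 1: a factorization of $n$.} To each prime $p$ and each integer $1\leq l\leq\nu_p(n)$ we associate the set
\[
 J(p,l)=\big\{i\bigm|t_p(v_i)\geq l+\min_jt_p(v_j)\big\}\subset\{1,\dots,5\}.
\]
Let $n_J$ be the product of $p$ over all $(p,l)$ with $J(p,l)=J$. By Lemma~\ref{lem:position},
\[
 n=\prod_Jn_J,\qquad D_{ij}=\prod_{\#(J\cap\{i,j\})=1}n_J.
\]
A set $J$ separates six of the ten pairs $\{i,j\}$ if $\#J\in\{2,3\}$, and at most four otherwise. With $n'=\prod_{\#J\in\{2,3\}}n_J$, Lemma~\ref{lem:tight} yields
\[
 N^{5-30\eta}\leq\prod_{i<j}D_{ij}\leq n^4(n')^2.
\]
Hence $n'\gtrsim T^{1/2-15\eta}$.

For two disjoint pairs $\{i,j\}$ and $\{k,l\}$, let $\beta_{ij|kl}$ be the product of those $n_J$ for which $J\cap\{i,j,k,l\}$ is one of the two pairs. There are fifteen such numbers, and their product is $(n')^3$. After relabeling, we may assume
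\begin{equation}\label{beta}
 \beta_{12|34}\geq(n')^{1/5}\gtrsim T^{1/10-3\eta}.
\end{equation}

\textbf{Step 2: the choices of $n$.} Comparing the exponents of each $n_J$, we find
\[
 D_{12}D_{34}\,\beta_{12|34}^2=D_{13}D_{24}\,\beta_{13|24}^2=D_{14}D_{23}\,\beta_{14|23}^2.
\]
By \eqref{sine}, the Pl\"ucker relation $s_{12}s_{34}=s_{13}s_{24}-s_{14}s_{23}$ now takes the form
\[
 \tau_{12}\tau_{34}\,\beta_{12|34}^2=\tau_{13}\tau_{24}\,\beta_{13|24}^2-\tau_{14}\tau_{23}\,\beta_{14|23}^2.
\]
There are $O(T^{24\eta})$ choices for these six numbers $\tau_{ij}$, and we fix one. Then $\beta=\beta_{13|24}$ and $\beta'=\beta_{14|23}$ determine $\beta_{12|34}$. The integer $n\leq4T$ is a multiple of $\beta\beta'\beta_{12|34}$. By \eqref{beta}, the number of possible $n$ is
\[
 \lesssim\sum_{\beta,\beta'\leq4T}\frac{T^{9/10+3\eta}}{\beta\beta'}\lesssim T^{9/10+4\eta}.
\]

\textbf{Step 3: the choices of $|m|^2$.} Once $n$ is fixed, its divisors $D_{12},D_{13},D_{23}$ can be chosen in $O(T^\eta)$ ways. The numbers $s_{ij}$ are the sines of the angles between vectors in a plane, so they satisfy
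\[
 4s_{12}^2s_{13}^2s_{23}^2=2\big(s_{12}^2s_{13}^2+s_{12}^2s_{23}^2+s_{13}^2s_{23}^2\big)-s_{12}^4-s_{13}^4-s_{23}^4.
\]
Substitute $s_{ij}=\tau_{ij}|m|/D_{ij}$. The left side becomes a known nonzero multiple of $|m|^6$ and the right side a known multiple of $|m|^4$. This determines $|m|^2$.

Altogether there are $O(T^{9/10+29\eta})$ pairs $(n,|m|^2)$, and $29\eta<1/20$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:almost}}
Let $\mathcal B$ consist of those $N$ for which $8q>N^\delta$, or for which some $\Gamma_m(\cQ_{\rm tight})$ has a clique with five vertices. This set does not depend on $f$. By Proposition~\ref{prop:tight},
\[
 \#(\mathcal B\cap(T/2,T])\lesssim\sum_{q\gtrsim T^\delta}\frac T{q^2}+T^{19/20}\lesssim T^{1-\delta},
\]
and dyadic summation gives the stated size of $\mathcal B$. For $N\notin\mathcal B$, Proposition~\ref{prop:loose} and Lemma~\ref{lem:graph}(ii) give
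\[
 \Omega=\Omega(\cQ_{\rm loose})+\Omega(\cQ_{\rm tight})\leq\frac1{10}\Omega+\frac34\Omega+O(1).
\]
As $\Omega$ is a finite sum, we conclude that $\Omega\lesssim1$. The theorem follows from \eqref{reduction}.\qed

\subsection{Examples}
Two standard examples put the result in context.

Example 1: Zygmund's proof on $\T^2$ uses that a nonzero vector is a sum of two points of a circle in at most two ways. There is no such bound on $\T^3$. For $N=5^j+1$ and $m=(0,0,2)$, the set $V_m$ corresponds to the representations of $5^j$ as a sum of two squares, so $\#V_m=4(j+1)$.

Example 2: The dimension cannot be raised. On $\T^4$, take $\phi(x)=\sum_{|\xi|^2=N}\me^{2\pi\mi\xi\cdot x}$ with $N$ odd. By Jacobi's formula the sum has $r=8N\sum_{l\mid N}l^{-1}$ terms, and $|\phi(x)|\geq r/2$ for $|x|\leq1/(10\sqrt N)$. Hence
\[
 \frac{\|\phi\|_{L^4(\T^4)}^4}{\|\phi\|_{L^2(\T^4)}^4}\gtrsim\frac{r^2}{N^2}\gtrsim\Big(\sum_{l\mid N}\frac1l\Big)^2,
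\]
which is unbounded.

\section{Estimate for All Eigenvalues}\label{sec:all}
\subsection{Facts on heights}
We write $h$ for the logarithmic Weil height over $\Q$, so that
\[
 h(1:x_1:\dots:x_l)=\sum_{p\leq\infty}\log\max\{1,|x_1|_p,\dots,|x_l|_p\}.
\]
The following properties can be found in \cite[Theorems B.2.5 and B.3.2]{HS}. Let $W$ be a smooth projective variety over $\Q$.
\begin{itemize}
\item Up to $O(1)$, the height $h_L$ depends only on the class of the divisor $L$ and is additive in $L$. If $L$ is effective, $h_L$ is bounded below off the support of $L$.
\item Suppose nonzero rational functions $g_j$ define a morphism $(1:g_1:\dots:g_l)$ on $W$. The pullback of the first coordinate hyperplane is a divisor $L$ with multiplicity $\max\{0,-\ord_Yg_1,\dots,-\ord_Yg_l\}$ along each prime divisor $Y$, and $h_L=h(1:g_1:\dots:g_l)+O(1)$.
\item A rational map $\Psi$ between projective spaces satisfies $h(\Psi(P))\lesssim_\Psi h(P)+1$ on a dense open set.
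\end{itemize}

\subsection{Counting fractions}
The next proposition is the only place where (V) is used.

\begin{prop}\label{prop:vojta}
Assume \textup{(V)} and let $\varepsilon>0$. Let $A\geq2$ be an integer, and let $\mathcal R$ be a set of positive rational numbers in one class modulo squares. Suppose that each $y/z\in\mathcal R$, written in lowest terms, satisfies
\begin{equation}\label{hyp}
 y+z\leq A^{1/\varepsilon},\qquad\gcd(yz,A)\Big(\frac{\gcd(y+z,A)}{y+z}\Big)^2\geq A^\varepsilon.
\end{equation}
Then $\#\mathcal R\lesssim_\varepsilon1$.
\end{prop}
\begin{proof}
In this proof the constants may depend on $\varepsilon$. Fix an even integer $s$ with $s\varepsilon\geq5+2/\varepsilon$. On the affine space $\mathbb A^s$ with coordinates $(r_1,u_2,\dots,u_s)$, put $r_j=r_1u_j^2$ for $j\geq2$. The function $\rho=r_1^{s/2}u_2\cdots u_s$ satisfies $\rho^2=r_1\cdots r_s$. Consider the nonzero rational $s$-form
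\[
 \omega=\frac1\rho\,\frac{\dif r_1}{1+r_1}\wedge\dots\wedge\frac{\dif r_s}{1+r_s}.
\]
By resolution of singularities, there is a smooth projective variety $W$ over $\Q$, birational to $\mathbb A^s$, on which all the maps
\begin{gather*}
 (1:r_j:r_j^{-1})\quad(1\leq j\leq s),\qquad(1:r_1:r_1^{-1}:\dots:r_s:r_s^{-1}),\\
 \big(1:(1+r_1)^{-1}:\dots:(1+r_s)^{-1}\big)
\end{gather*}
are morphisms. Let $L_j$, $L_*$ and $L_+$ be the respective pullback divisors. If $Y$ is a prime divisor and $o_j=\ord_Yr_j$, their multiplicities along $Y$ are
\[
 |o_j|,\qquad\max_j|o_j|,\qquad\max_j\max\{0,\ord_Y(1+r_j)\}.
\]
We postpone the proof of the following inequality between divisors.

\textbf{Claim:} $2\operatorname{div}\omega\geq L_2+\dots+L_s-L_*-2L_+$.

Since $\operatorname{div}\omega$ is a canonical divisor, the claim gives
\begin{equation}\label{heights}
 2h_{K_W}\geq\Big(\sum_{j=1}^sh_{L_j}-h_{L_*}\Big)-h_{L_1}-2h_{L_+}-O(1)
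\end{equation}
on a dense open set $U$ common to $\mathbb A^s$ and $W$. Fix a very ample divisor $B$ on $W$. After shrinking $U$, we also have $h_B\lesssim1+h(1:r_1:u_2:\dots:u_s)$ on $U$.

Take any tuple $(y_j/z_j)_{j=1}^s\in\mathcal R^s$. Its entries agree modulo squares, so there is $P\in\mathbb A^s(\Q)$ with $r_j(P)=y_j/z_j$. Suppose that $P\in U$. Since $r_j(P)>0$, we have, up to $O(1)$,
\begin{align*}
 h_{L_j}(P)&=\log(y_jz_j)+|\log(y_j/z_j)|,\\
 h_{L_*}(P)&=\log\operatorname{lcm}_j(y_jz_j)+\max_j|\log(y_j/z_j)|,\\
 h_{L_+}(P)&=\log\operatorname{lcm}_j(y_j+z_j).
\end{align*}
For positive integers $l_1,\dots,l_s$, one checks prime by prime that
\[
 \operatorname{lcm}_jl_j\ \Big|\ A\prod_j\frac{l_j}{\gcd(l_j,A)}.
\]
Applied to $l_j=y_jz_j$ and to $l_j=y_j+z_j$, this gives
\begin{align*}
 \sum_jh_{L_j}(P)-h_{L_*}(P)&\geq\sum_j\log\gcd(y_jz_j,A)-\log A-O(1),\\
 h_{L_+}(P)&\leq\sum_j\log\frac{y_j+z_j}{\gcd(y_j+z_j,A)}+\log A+O(1).
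\end{align*}
Also $h_{L_1}(P)\leq(2/\varepsilon)\log A+O(1)$. From \eqref{hyp} and \eqref{heights} we deduce
\[
 h_{K_W}(P)\geq\frac12\Big(s\varepsilon-3-\frac2\varepsilon\Big)\log A-O(1)\geq\log A-O(1).
\]
On the other hand, \eqref{hyp} implies $h_B(P)\leq C_1\log A$ with $C_1=C_1(\varepsilon)$. Apply (V) with $\gamma=1/(2C_1)$, and remove the resulting set $Z$ from $U$. The two bounds then show that $P\in U$ is possible only if $A\leq A_0(\varepsilon)$.

If $A\leq A_0$, the first condition in \eqref{hyp} bounds $\#\mathcal R$. If $A>A_0$, then $\mathcal R^s$ lies in the image of $\mathbb A^s\setminus U$ under $(r_1,\dots,r_s)$. This image has dimension less than $s$, so a nonzero polynomial $\Phi$, depending only on $\varepsilon$, vanishes on $\mathcal R^s$. It follows that $\#\mathcal R\leq\deg\Phi$.
\end{proof}

\begin{proof}[Proof of the claim]
Fix a prime divisor $Y$. If all $r_j$ and $1+r_j$ have order $0$ along $Y$, then $\omega$ is regular there and the right side has multiplicity $0$.

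In general, a wedge product of forms $\dif g/g$ has at most a simple pole along $Y$. We write
\[
 \frac{\dif r_j}{1+r_j}=\frac{r_j}{1+r_j}\cdot\frac{\dif r_j}{r_j}\quad\text{if }o_j>0,\qquad
 \frac{\dif r_j}{1+r_j}=\frac{\dif(1+r_j)}{1+r_j}\quad\text{if }o_j\leq0.
\]
As $2\ord_Y\rho=\sum_jo_j$, we obtain
\[
 2\ord_Y\omega\geq2\sum_j\max\{o_j,0\}-\sum_jo_j-2=\sum_{j=1}^s|o_j|-2.
\]
If some $1+r_j$ vanishes along $Y$, then $2L_+$ has multiplicity at least $2$, and we are done. In the remaining case some $o_j$ is nonzero. All the $o_j$ have the same parity, because $r_j/r_1$ is a square. Hence $|o_1|+\max_j|o_j|\geq2$, and the claim follows again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}
We first reduce to admissible sets. Let $\phi$ be a nonconstant eigenfunction on a flat torus. In a basis of the dual lattice, its frequencies lie in a finite symmetric set $S\subset\Z^3$ on which some real positive definite quadratic form equals $1$. These conditions are linear equations with integer coefficients for the entries of the form. Rational solutions are dense among the real ones, so there is a rational positive definite solution. A suitable multiple of it gives a Euclidean structure in which $S$ is admissible. The additive relations in $S$ are unchanged, so \eqref{reduction} holds. It remains to prove $\Omega\lesssim1$ for every admissible $S$.

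In the notation of Section~\ref{subsec:prep}, put
\[
 g_1=\gcd(e_1,b_1),\qquad R_1=\frac{\alpha_2\alpha_3e_2e_3\,g_1^2}{e_1^2}.
\]
We say that $Q$ is \emph{rich at $i$} if $R_i\geq M^{1/18}$, and \emph{poor at $i$} if $(4\alpha_ig_i)^3<b_i$. Let $\cQ_{\rm rich}$ and $\cQ_{\rm poor}$ be the sets of $Q$ with the respective property at $i=1$, and let $\cQ_0=\{Q\in\cQ\mid M<2^{28}\}$.

\textbf{Step 1: decomposition.} Suppose that $Q\notin\cQ_0$ is rich at no index. Since
\[
 R_1R_2R_3=(\alpha_1\alpha_2\alpha_3\,g_1g_2g_3)^2,
\]
we have $\alpha_ig_i<M^{1/12}$ for each $i$. Moreover, $e_1e_2e_3\leq M$ by \eqref{divides}, so
\[
 M^{1/9}>R_2R_3\geq\frac{e_1^2}{e_2e_3}\geq\frac{e_1^3}M.
\]
Thus $c_1=M/e_1>M^{1/2}$, and likewise for $c_2,c_3$. By \eqref{sum}, at least two indices satisfy $X_i\leq2N$. For them,
\[
 b_i\geq\tfrac12c_i>\tfrac12M^{1/2}\geq64M^{1/4}>(4\alpha_ig_i)^3.
\]
So $Q$ is poor at two or more indices. By symmetry,
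\begin{equation}\label{split}
 \Omega\leq\Omega(\cQ_0)+3\,\Omega(\cQ_{\rm rich})+\frac32\,\Omega(\cQ_{\rm poor}).
\end{equation}
Since $y+z\leq M$, Lemma~\ref{lem:graph}(i) gives $\Omega(\cQ_0)\lesssim1$.

\textbf{Step 2: rich parallelograms.} Fix $m_1=m$. The integer $A=a_1b_1^2c_1$ depends only on $m$, and $2\leq A\leq M^4$. By \eqref{divides} and \eqref{factor}, $\alpha_2\alpha_3e_2e_3$ is a common divisor of $yz$ and $A$, while $g_1b_1/\alpha_1$ is a common divisor of $y+z$ and $A$. Hence for $Q\in\cQ_{\rm rich}$,
\[
 A\geq\gcd(yz,A)\Big(\frac{\gcd(y+z,A)}{y+z}\Big)^2\geq R_1\geq M^{1/18}\geq A^{1/72}.
\]
In particular $y+z\leq M\leq A^{18}$, so \eqref{hyp} holds with $\varepsilon=1/72$. By Lemma~\ref{lem:position} and Proposition~\ref{prop:vojta}, the ratio $X_2/X_3=y/z$ takes $O(1)$ values for each $m$. Lemma~\ref{lem:graph}(i) now gives $\Omega(\cQ_{\rm rich})\lesssim1$.

\textbf{Step 3: poor parallelograms.} We show that $\Gamma_m(\cQ_{\rm poor})$ has no triangle. Let $p\mid b_1$ and $\nu=\nu_p(b_1)$. By \eqref{factor},
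\[
 \nu_p(y+z)-\nu=\nu_p(e_1)-\n_p(\alpha_1).
\]
At most one term on the right is nonzero, and $\nu_p(\alpha_1)\leq\nu$. Therefore
\[
 \min\{|\nu_p(y+z)-\nu|,\nu\}=\nu_p(\alpha_1g_1).
\]
With $\ell=|t_p(v)-t_p(w)|$, formula \eqref{distance} then yields
\begin{equation}\label{edge}
 \min\{|\ell-\nu|,\nu\}\leq\nu_p(4\alpha_1g_1).
\end{equation}
On the edges of a triangle, the three values of $\ell$ can be labeled so that $\ell_3=\ell_1+\ell_2$. Then
\[
 \nu=(\ell_3-\nu)-(\ell_1-\nu)-(\ell_2-\nu),
\]
so the three left sides of \eqref{edge} add up to at least $\nu$. This holds for every $p\mid b_1$. Hence $b_1$ divides the product of $4\alpha_1g_1$ over the three edges. For three poor edges that product is less than $b_1$, which is a contradiction. By Lemma~\ref{lem:graph}(ii), $\Omega(\cQ_{\rm poor})\leq\frac12(\Omega+2)$.

Substituting these bounds into \eqref{split}, we arrive at $\Omega\leq\frac34\Omega+O(1)$. Thus $\Omega\lesssim1$, and \eqref{reduction} completes the proof.\qed

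\end{document}
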